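\documentclass{amsart}

\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\numberwithin{equation}{section}

\newcommand{\cc}{{\mathbb C}}
\newcommand{\rr}{{\mathbb R}}
\newcommand{\Oo}{{\mathcal O}}
\newcommand{\Nn}{{\mathcal N}}
\newcommand{\Ll}{{\mathcal L}}
\newcommand{\Mm}{{\mathfrak M}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Irr}{Irr}

\begin{document}

\title[Irreducibility]{Irreducibility of the stable locus of wild character varieties and of other symplectic moduli spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The wild character variety of irreducible connections on a curve, with arbitrary fixed formal types at the poles, is irreducible or empty. So are the stable loci of all multiplicative quiver varieties, and the spaces of stable sheaves on a Poisson surface with fixed restriction to the anticanonical curve.
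\end{abstract}

\maketitle

\section{Introduction}

Let $\Sigma$ be a compact Riemann surface of genus $g$ with marked points $a_1,\ldots ,a_m$, where $m\geq 1$. At each $a_j$ fix a formal connection $\widehat V_j$ of rank $n$ over $\cc ((z_j))$. It may be irregular and ramified, and its formal monodromy is arbitrary. Let $M(\widehat V)$ denote the set of isomorphism classes of irreducible algebraic connections on $\Sigma -\{ a_1,\ldots ,a_m\}$ having these formal types. Monodromy and Stokes data make it a smooth symplectic variety, the stable locus of a {\em wild character variety} \cite{Boalch, BY}. Its dimension is
\begin{equation}
\label{dimintro}
d=2+(2g-2+m)n^2+\sum_{j}\bigl( \Irr (\widehat V_j^{\ast}\otimes \widehat V_j)-\dim \End (\widehat V_j)\bigr) ,
\end{equation}
where $\Irr$ is the irregularity and $\End$ means horizontal endomorphisms.

For $g=0$ and $d=0$, Katz \cite{Katz} and Bloch and Esnault \cite{BE} showed that $M(\widehat V)$ has at most one point. In the tame case with generic semisimple monodromy, Hausel, Letellier and Rodriguez-Villegas \cite{HLRV} proved connectedness by counting points over finite fields. Hausel, Mereb and Wong \cite{HMW} extended the point count to a class of generic unramified wild character varieties. Recently Shu \cite{Shu} proved irreducibility of tame character varieties without genericity, using nonabelian Hodge theory and multiplicative quiver varieties together with \cite{HLRV}.

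Here we settle the question for all formal types.

\begin{theorem}
\label{main}
For any genus, any rank and any $\widehat V_1,\ldots ,\widehat V_m$, the variety $M(\widehat V)$ is irreducible or empty.
\end{theorem}

This is a case of Theorem \ref{diagrams}, which allows arbitrary Stokes diagrams and weights. The same method applies to two other families of symplectic moduli spaces.

\begin{theorem}
\label{quivers}
Let $\Lambda ^q$ be the multiplicative preprojective algebra of any finite quiver, with any parameter $q$. For any dimension vector and any stability parameter $\theta$, the variety of $\theta$-stable representations of $\Lambda ^q$ is irreducible or empty.
\end{theorem}

\begin{theorem}
\label{sheaves}
Let $X$ be a polarized smooth complex projective surface, $\sigma$ a nonzero section of $K_X^{-1}$, and $F$ a coherent sheaf on the divisor of $\sigma$. Consider the Gieseker stable sheaves $E$ of Chern character $v$ for which there is an exact sequence
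\begin{equation}
\label{restr}
0\rightarrow E\otimes K_X\stackrel{\sigma}{\rightarrow} E\rightarrow F\rightarrow 0.
\end{equation}
Their locus in the moduli space is empty, or irreducible of dimension $2-\chi (v,v)-\dim \End (F)$.
\end{theorem}

Multiplicative quiver varieties were introduced by Crawley-Boevey and Shaw \cite{CBS} and by Yamakawa \cite{Yamakawa}. Their local structure was determined by Kaplan and Schedler \cite{KS}. For the additive version, irreducibility is due to Crawley-Boevey \cite{CB}.

Moduli spaces of sheaves on a Poisson surface are Poisson \cite{Bottacin}, and the connected components of the loci in Theorem \ref{sheaves} are symplectic leaves \cite{Rains}. The theorem says that such a leaf is determined by $v$ and $F$. For irreducibility of the ambient moduli spaces, see Yoshioka \cite{Yoshioka}.

Our results concern only stable objects, and only the group $GL_n$. We do not address nonemptiness.

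\medskip

\begin{center}
{\large \em Outline of the proof}
\end{center}

We start from an argument of Mukai \cite{Mukai} for K3 surfaces, extended to higher dimensional moduli spaces by Kaledin, Lehn and Sorger \cite[Theorem 4.1]{KLS}. Suppose $Y$ is a {\em compact} component of dimension $d$, with universal family $\Nn$. If a stable sheaf $M$ lies outside $Y$, then $R\Hom (M,\Nn )$ is, up to shift, a vector bundle of rank $d-2$, whose class $c_d$ is zero. If $M$ lies in $Y$, this class is nonzero. But the class depends only on the numerical invariants of $M$. So nothing lies outside $Y$.

Character varieties are not compact, and most of the work takes place at the boundary. We need a compactification over which the complex extends, in such a way that no new cohomology appears in degrees $0$ and $2$, and the Chern classes remain independent of $M$.

We obtain it by triangulating the surface. A local system becomes a representation of the poset of simplices, and we let the maps in this representation degenerate. The resulting quiver has no oriented cycles, so its moduli spaces are projective. We will see that the real parts of the exponential factors supply weights for which every irreducible connection is stable. McGerty and Nevins \cite{MN} used a different compactification by a layered quiver, also with an extended complex, to study the cohomology of multiplicative quiver varieties.

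Fixing the formal types cuts down the degree zero term of the complex. The condition imposed depends on $M$ only through its formal types. Hence a single blow-up extends it over the boundary for all $M$ at once. Finally, a cohomology class in degree $0$ or $2$ at a boundary point gives a morphism from $M$ or to $M$, and stability excludes this.

Section \ref{criterion} isolates the general criterion. Sections \ref{review} to \ref{irrstokes} prove Theorem \ref{main}, and Sections \ref{irrquiver} and \ref{irrsheaves} prove the other two theorems. Section \ref{example} shows that stability cannot be omitted.

\section{Preliminary facts}
\label{prelim}

We use two kinds of projective moduli space $\Mm$ over $\cc$.

The first is attached to a finite quiver without oriented cycles, a dimension vector, and a real linear form $\theta$ vanishing on that vector. A representation is {\em semistable} (resp.\ {\em stable}) if $\theta (U)\geq 0$ (resp.\ $\theta (U)>0$) for all proper nonzero subrepresentations $U$. Only finitely many signs are involved, so $\theta$ may be replaced by an integral form. King \cite{King} constructs the projective moduli space of semistable representations.

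The second is the moduli space of Gieseker semistable sheaves of given Chern character on a polarized surface \cite{HL}.

In both cases $\Mm$ is a GIT quotient $R/\!/G$, where $R$ carries a $G$-equivariant family of semistable objects. We take $G$ to be the group of changes of basis of total determinant one. Then the stable points have closed orbits and finite stabilizers. A stable object has only scalar endomorphisms. A nonzero morphism, in either direction, between a stable and a semistable object with the same invariants is an isomorphism. A family $\Nn$ of semistable objects over $Y$ gives a map $Y\rightarrow \Mm$, whose fiber over a stable point $M$ consists of those $y$ with $\Nn _y\cong M$.

\begin{lemma}
\label{complete}
Suppose $Z\subset \Mm$ is an irreducible closed subvariety meeting the stable locus. There is a family of semistable objects over a smooth irreducible projective variety $Y$, such that $Y\rightarrow \Mm$ is generically finite with image $Z$.
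\end{lemma}
\begin{proof}
Let ${\mathcal Z}\subset [R/G]$ be the reduced closure of the inverse image of the stable part of $Z$. Its good moduli space is $Z$. Apply Kirwan's partial desingularization \cite{Kirwan}, in the form given by Edidin and Rydh \cite{ER} for possibly singular stacks. It provides a Deligne-Mumford stack ${\mathcal Z}'$ with finite inertia and a map ${\mathcal Z}'\rightarrow {\mathcal Z}$ which is an isomorphism over the stable part, such that the coarse space of ${\mathcal Z}'$ is projective over $Z$. By \cite[Proposition 2.6]{Vistoli} there is a finite surjection from a scheme onto ${\mathcal Z}'$. This scheme is finite over the coarse space, hence projective. Let $Y$ be a resolution of a component dominating $Z$.
\end{proof}

Suppose a vector bundle on such a $Y$ has a subbundle defined over a dense open set $Y^{\circ}$. Resolving the corresponding rational section of the Grassmann bundle, we can replace $Y$ by a smooth projective birational model, unchanged over $Y^{\circ}$, on which it extends as a subbundle. We call this a {\em modification}. An identity between bundle maps, or the assertion that a map sends one subbundle into another, holds on $Y$ as soon as it holds on the fibers over $Y^{\circ}$. We refer to this as {\em continuity}.

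\section{Mukai's connectedness argument}
\label{criterion}

For a complex of vector bundles
$$
C:\qquad C^0\stackrel{\partial ^0}{\longrightarrow} C^1\stackrel{\partial ^1}{\longrightarrow} C^2
$$
write $[C]=[C^0]-[C^1]+[C^2]$. The following is the calculation of \cite[Theorem 4.1]{KLS}, except that we allow nonreduced points.

\begin{lemma}
\label{chern}
Let $Y$ be a smooth irreducible projective variety of dimension $d\geq 2$, and suppose $[C]$ has rank $2-d$. Suppose that $\partial ^0$ is injective and $\partial ^1$ is surjective on the fibers outside a nonempty finite set. Suppose that near each point of this set, $C$ is the direct sum of an exact complex and a complex
$$
\Oo \stackrel{x}{\rightarrow} \Oo ^d\stackrel{x'}{\rightarrow} \Oo ,
$$
in which the entries of $x$ and those of $x'$ generate the same ideal, contained in the maximal ideal. Then $c_d(-[C])$ has positive degree.
\end{lemma}
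\begin{proof}
Let $\pi$ be the blow-up of these ideals, with exceptional Cartier divisor $E$. The local form shows that the image of $\pi ^{\ast}\partial ^0$ lies in a subbundle $A\subset \pi ^{\ast}C^1$ with $A/\pi ^{\ast}C^0\cong \Oo _E(E)$. It also shows that the image $B$ of $\pi ^{\ast}\partial ^1$ is locally free, with $\pi ^{\ast}C^2/B\cong \Oo _E$. The middle cohomology $W$ of $A\rightarrow \pi ^{\ast}C^1\rightarrow B$ is a vector bundle of rank $d-2$, and
$$
-\pi ^{\ast}[C]=[W]+[\Oo (E)]+[\Oo (-E)]-2[\Oo ].
$$
Therefore $\pi ^{\ast}c(-[C])=c(W)(1-E^2)$. The terms of $\pi ^{\ast}C$ are trivial on $E$, so
$$
c(W)\cdot E=(1+E^2+E^4+\cdots )\cdot E.
$$
Since $-E$ is ample on $E$, we have $(-E)^{d-1}\cdot E>0$. If $d$ were odd we would get $0=c_{d-1}(W)\cdot E=E^d$, a contradiction. So $d$ is even, and the degree of $c_d(-[C])$ is $-c_{d-2}(W)\cdot E^2=-E^d>0$.
\end{proof}

Let $P$ be a nonempty variety, not assumed irreducible, with a morphism to the stable locus of $\Mm$. Denote its image by $\Ll$, and let $d$ be an integer. Consider the following two conditions.

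\medskip

\noindent
{\bf (A)} The fibers of $P\rightarrow \Ll$ are the orbits of a connected algebraic group acting on $P$, and every irreducible component of $P$ has image of dimension at least $d$.

\medskip

\noindent
{\bf (B)} Let $\Nn$ be any family of semistable objects over a smooth irreducible projective variety $Y$, with $\Nn _y\in \Ll$ for $y$ in a dense open set $Y^{\circ}$. After a modification of $Y$, there is a complex $C(M)$ as above for every $M\in \Ll$, such that:
\begin{enumerate}
\item[(B1)] the class $[C(M)]$ has rank $2-d$, and its Chern character in rational cohomology is independent of $M$;
\item[(B2)] for local Artinian subschemes $T\subset Y$ there are linear injections
$$
\ker (\partial ^0_T)\rightarrow \Hom (M_T,\Nn _T),\qquad
\ker \bigl( (\partial ^1_T)^{\ast}\bigr) \rightarrow \Hom (\Nn _T,M_T),
$$
compatible with restriction to the closed point, and bijective if $T\subset Y^{\circ}$.
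\end{enumerate}
Here $M_T$ is the constant family.

\begin{proposition}
\label{crit}
If {\rm (A)} and {\rm (B)} hold, then $P$ is irreducible and $\Ll$ has dimension $d$.
\end{proposition}
\begin{proof}
Suppose first that $d\leq 1$. Take $Y$ to be a point, corresponding to some $N\in \Ll$. For any $M\in \Ll$ the complex $C(M)$ has positive Euler characteristic, so there is a nonzero morphism between $M$ and $N$. Thus $\Ll$ is a point and $P$ is an orbit. Taking $M=N$ gives $d=h^1(C(N))\geq 0$, while (A) gives $d\leq 0$.

Now suppose $d\geq 2$. By (A), $\Ll$ contains a locally closed irreducible subvariety of dimension $d$. Let $Z$ be its closure. Take a family over $Y\rightarrow Z$ as in Lemma \ref{complete}, and modify it as in (B). Choose $M_0\in Z\cap \Ll$ general, so that its fiber in $Y$ is finite, nonempty, and contained in $Y^{\circ}$.

Outside this fiber, $C(M_0)$ has no fiberwise cohomology in degrees $0$ and $2$, by (B2). At a point $y$ of the fiber, both groups have dimension one. Up to an exact summand, the complex near $y$ therefore has the form $\Oo \stackrel{x}{\rightarrow}\Oo ^d\stackrel{x'}{\rightarrow}\Oo$, with $x$ and $x'$ vanishing only at $y$.

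For $T$ Artinian and supported at $y$, we have $x|_T=0$ exactly when an isomorphism $M_0\rightarrow \Nn _y$ lifts to a morphism over $T$. Such a lift is an isomorphism, so this happens exactly when $\Nn _T$ is constant. The same condition characterizes $x'|_T=0$. Thus $x$ and $x'$ generate the same ideal, and Lemma \ref{chern} gives $c_d(-[C(M_0)])\neq 0$.

Suppose there were a point $M_1\in \Ll$ outside $Z$. By (B2), $-[C(M_1)]$ would be the class of a vector bundle of rank $d-2$. Its $c_d$ would vanish, contradicting (B1). Hence $\Ll \subset Z$.

By (A), every irreducible component of $P$ now dominates $Z$. The components are invariant under the connected group. If $P_1$ and $P_2$ were different components, the images of $P_1-P_2$ and $P_2-P_1$ would be disjoint dense constructible subsets of $Z$, which is impossible.
\end{proof}

\section{Review of Stokes local systems}
\label{review}

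Let $S$ be a compact connected oriented surface of genus $g$ with $m\geq 1$ boundary circles, each having an angular coordinate $\vartheta$. A {\em diagram} is a finite covering $I\rightarrow \partial S$ together with a smooth function $h:I\rightarrow \rr$. On local sheets $s$ we get functions $h_s(\vartheta )$. We require that their graphs meet only in transverse double points, lying over distinct points of $\partial S$. These are the {\em crossings}. Elsewhere the sheets are totally ordered by $h$.

\begin{definition}
\label{stokesdef}
A {\em Stokes local system} is a local system $V$ on $S$ having, over the complement of the crossings in $\partial S$, an exhaustive increasing filtration by local subsystems $V_{\leq s}$ indexed by the sheets. At a crossing, the filtrations on the two sides agree except for the step between the two sheets being exchanged. There they read
$$
A\subset B\subset A'\qquad \mbox{and}\qquad A\subset B'\subset A',
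$$
and we require $B\cap B'=A$ and $B+B'=A'$.
\end{definition}

Write $V_{<s}$ for the step preceding $V_{\leq s}$, which is zero for the lowest sheet. The isomorphisms $B/A\cong A'/B'$ and $B'/A\cong A'/B$ glue the quotients $\gr _sV=V_{\leq s}/V_{<s}$ into a local system $\gr V$ on $I$.

Fix a local system $\Phi$ on $I$, with ranks $n_s>0$ adding up to $n$ over each point of $\partial S$. Assume $\int _I\rk (\Phi )h\, d\vartheta =0$. Say that $V$ has {\em type} $\Phi$ if $\gr V\cong \Phi$. Give any local subsystem $U\subset V$ the induced filtrations, and put
$$
\deg U=\int _{\partial S}\sum _s h_s\dim (\gr _sU)\, d\vartheta .
$$
Say that $V$ is {\em stable} if $\deg U>0$ for all proper nonzero $U$. Put
\begin{equation}
\label{dimdiag}
d=2+(2g-2+m)n^2+\nu -\dim \End (\Phi ),
\end{equation}
where $\nu$ is the sum of $n_sn_{s'}$ over all crossings of two sheets $s,s'$.

\subsection{The parameter space}

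Choose a base point of $S$ and the usual paths to the boundary circles, ending away from the crossings. Identify the base fiber of $V$ with $\cc ^n$. Going around the $j$-th circle gives a sequence of flags $F^0,\ldots ,F^{\ell}$ in $\cc ^n$, related as in Definition \ref{stokesdef}, and a monodromy matrix $\mu _j$ carrying $F^{\ell}$ to $F^0$. Let $P_j$ be the variety of such data whose graded local system is isomorphic to the part $\Phi _j$ of $\Phi$ over this circle.

The stable Stokes local systems of type $\Phi$, with trivialized base fiber, are parametrized by the stable points $P$ of the subvariety
\begin{equation}
\label{surface}
\Bigl\{ \prod _i[A_i,B_i]\prod _j\mu _j=1\Bigr\} \subset GL_n^{2g}\times \prod _jP_j.
\end{equation}
Stability is an open condition, for instance by Lemma \ref{stable} below. The isomorphism classes are the orbits of $GL_n$.

\begin{lemma}
\label{dimension}
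Every irreducible component of $P$ has dimension at least $d+n^2-1$.
\end{lemma}
\begin{proof}
Let $L$ be the Levi group of $F^0$, and let $u=(n^2-\dim L)/2$ be the dimension of the flag variety. Each crossing contributes an affine space of dimension $n_sn_{s'}$. So the sequences of flags form an irreducible variety of dimension $u+\nu _j$, where $\nu _j$ is the contribution of this circle to $\nu$.

Given the flags, the matrices $\mu _j$ form a bundle of affine spaces of dimension $u$ over the $L$-torsor of possible monodromies of $\gr V$. In this torsor, the isomorphism class of $\Phi _j$ is an orbit under conjugation by $L$, of dimension $\dim L-\dim \End (\Phi _j)$. Thus $P_j$ is irreducible of dimension $n^2+\nu _j-\dim \End (\Phi _j)$.

Up to sign, $\det \mu _j$ is the determinant of the graded monodromy. It is therefore constant on $P_j$. If \eqref{surface} is nonempty, the product defining it takes values in $SL_n$, so it imposes at most $n^2-1$ conditions. Adding up gives the bound.
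\end{proof}

\subsection{The diagram of an irregular singularity}

Return to the formal connections $\widehat V_j$. By the formal classification, they are equivalent to a local system $\Phi$ on a finite covering $I$ of the circles of directions at the $a_j$. The sheets of $I$ are the exponential factors $q_s=\sum c_{s,k}z^{-k}$, finite sums over positive rational $k$.

Let $S\subset \Sigma$ be the complement of the discs $|z_j|<\rho$. For $z=\rho e^{i\vartheta}$ put
$$
p_s(\vartheta )={\rm Re}\sum _k \frac{i}{k}c_{s,k}z^{-k},\qquad \mbox{so that}\qquad p'_s={\rm Re}\, q_s.
$$
This is a single-valued function $p$ on $I$. Consider $\delta =p_{s'}-p_s$ for two distinct sheets, and let $k$ be the pole order of $q_{s'}-q_s$. As $\rho \rightarrow 0$, the function $\rho ^k\delta$ converges in $C^2$ to a nonzero solution of $\delta _0''=-k^2\delta _0$. So for small $\rho$,
\begin{equation}
\label{convex}
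\delta '(\vartheta )=0\quad \Longrightarrow \quad \delta (\vartheta )\delta ''(\vartheta )<0 .
\end{equation}
This condition is open in the $C^2$ topology. We perturb $p$ slightly to separate simultaneous crossings, and obtain a diagram with $h=p'$. Note that $\int _I\rk (\Phi )h\, d\vartheta =0$.

\begin{theorem}[Deligne, Malgrange, Sibuya]
\label{rh}
Algebraic connections on $\Sigma -\{ a_j\}$ whose exponential factors are among the sheets of $I$ are equivalent to Stokes local systems $V$ for this diagram. The formal types correspond to $\gr V$. Subconnections correspond to the local subsystems whose induced filtrations satisfy Definition \ref{stokesdef}.
\end{theorem}
\begin{proof}
See \cite[Chapter IV]{Malgrange} and \cite{BoalchTop}. The formulation at a small finite radius is in \cite[\S 3.3]{STWZ}. To compare the two, note that near a Stokes direction each pair of sheets crosses at most once. The exchanges there form a reduced word. A chain of flags along such a word is determined by its two ends, and exists precisely when they are split by a common grading. This last property is the usual Stokes condition.
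\end{proof}

Counting the zeros of ${\rm Re}(q_s-q_{s'})$ shows that $\nu$ is the sum of the irregularities in \eqref{dimintro}. So the two definitions of $d$ agree.

\begin{lemma}
\label{irrstable}
For this diagram, $V$ is stable if and only if the corresponding connection is irreducible.
\end{lemma}
\begin{proof}
Let $U\subset V$ be a local subsystem. At a crossing $\vartheta _0$, name the sheets so that $s<s'$ just before $\vartheta _0$, and put
$$
\varepsilon =\dim (U\cap A')+\dim (U\cap A)-\dim (U\cap B)-\dim (U\cap B').
$$
Then $\varepsilon \geq 0$, with equality exactly when $U$ satisfies Definition \ref{stokesdef} at this crossing. On passing $\vartheta _0$, the dimension of $\gr _sU$ increases by $\varepsilon$ and that of $\gr _{s'}U$ decreases by $\varepsilon$. Integrating $h=p'$ between crossings gives
$$
\deg U=\sum _{\rm crossings}\varepsilon \cdot (p_{s'}-p_s)(\vartheta _0).
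$$
The derivative of $\delta =p_{s'}-p_s$ changes from positive to negative at $\vartheta _0$, so $\delta (\vartheta _0)>0$ by \eqref{convex}. Thus $\deg U\geq 0$, with equality exactly for the subconnections.
\end{proof}

\section{The cellular compactification}
\label{cellular}

Consider again an arbitrary diagram. Triangulate $S$ so that no vertex is a crossing and each boundary edge contains at most one crossing. Mark an interior point on every boundary edge, taking the crossing if there is one. These points cut $\partial S$ into arcs $\gamma _v$, one around each boundary vertex $v$. Put
$$
\lambda _{v,s}=\int _{\gamma _v}h_s\, d\vartheta .
$$
These numbers increase strictly with $s$, for the order at $v$.

Define a quiver $\Gamma$ as follows. It has a node for each simplex $c$, and an arrow $c\rightarrow c'$ whenever $c$ is a proper face of $c'$. For each boundary vertex $v$ and each sheet $s$ over $v$ other than the highest, it has a further node $(v,s)$ with a single arrow $(v,s)\rightarrow v$. There are no oriented cycles.

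A Stokes local system $V$ gives a representation of $\Gamma$. At $c$ we place the space $V_c$ of sections over the simplex, and at $(v,s)$ we place $V_{v,\leq s}$. The arrows are parallel transport and inclusion. This functor is fully faithful. For a representation $U$ of $\Gamma$, set
$$
\theta (U)=\tau \sum _{c\rightarrow c'}(\dim U_{c'}-\dim U_c)+\sum _{v,s}\lambda _{v,s}(\dim U_{v,s}-\dim U_{v,s^-}).
$$
Here $s^-$ is the sheet preceding $s$. We read $U_{v,s}$ as $U_v$ for the highest sheet, and $U_{v,s^-}$ as zero for the lowest. Choose $\tau$ larger than the absolute value of the second sum on all dimension vectors with entries at most $n$.

We have $\theta (V)=0$ if $V$ has type $\Phi$. The coefficient in $\theta$ of each node $(v,s)$ is strictly negative.

\begin{lemma}
\label{stable}
A Stokes local system of type $\Phi$ is stable if and only if its representation is $\theta$-stable. In any $\theta$-semistable representation, the arrows $(v,s)\rightarrow v$ are injective.
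\end{lemma}
\begin{proof}
For a subrepresentation $U\subset V$, every term of the first sum is nonnegative. If one is positive then $\theta (U)>0$, by the choice of $\tau$. Otherwise the $U_c$ form a local subsystem $U'$, and $U_{v,s}\subset U'_v\cap V_{v,\leq s}$. By the sign of the coefficients, $\theta (U)\geq \deg U'$, with equality exactly when all these inclusions are equalities. This proves the first statement.

For the second, a nonzero kernel would be a subrepresentation concentrated at $(v,s)$, on which $\theta$ is negative.
\end{proof}

Let $\Mm$ be the moduli space of $\theta$-semistable representations of this dimension vector. We get a morphism from $P$ to its stable locus, with image $\Ll$. The fibers are the $GL_n$-orbits, of dimension $n^2-1$. So Lemma \ref{dimension} gives condition (A).

\section{Irreducibility for Stokes local systems}
\label{irrstokes}

It remains to verify (B). Let $\Nn$, $Y$ and $Y^{\circ}$ be as in that condition.

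\subsection{The modification}

By continuity, the maps $\Nn _c\rightarrow \Nn _{c'}$ form a commutative diagram. By Lemma \ref{stable} and continuity, the nodes $(v,s)$ give a flag of subbundles $\Nn _{v,\leq s}\subset \Nn _v$ on all of $Y$.

Let $e$ be a boundary edge with ends $v,v'$. For a Stokes local system $V$, the subspaces $V_{v,<s}$ and $V_{v',<s}$ of $V_e$ are nested, by Definition \ref{stokesdef}. Call the larger one $V_{e,<s}$, and define $V_{e,\leq s}$ in the same way. The maps
$$
V_{v,\leq s}/V_{v,<s}\rightarrow V_{e,\leq s}/V_{e,<s}\leftarrow V_{v',\leq s}/V_{v',<s}
$$
are isomorphisms, and they give the parallel transport of $\gr V$.

We obtain subbundles $\Nn _{e,<s}\subset \Nn _{e,\leq s}\subset \Nn _e$ over $Y^{\circ}$. Modify $Y$ so that they extend. By continuity, the map $\Nn _v\rightarrow \Nn _e$ sends $\Nn _{v,<s}$ into $\Nn _{e,<s}$ and $\Nn _{v,\leq s}$ into $\Nn _{e,\leq s}$.

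For a boundary simplex $c$, put
$$
G_c=\bigoplus _s\Hom (\Phi _{c,s},\Nn _{c,\leq s}/\Nn _{c,<s}),
$$
and consider the simplicial coboundary
\begin{equation}
\label{gradedcx}
\bigoplus _{v\in \partial S}G_v\longrightarrow \bigoplus _{e\subset \partial S}G_e.
\end{equation}
At $y\in Y^{\circ}$ its kernel is $\Hom (\Phi ,\gr \Nn _y)$, whose dimension is always $\dim \End (\Phi )$. So \eqref{gradedcx} has constant rank on $Y^{\circ}$. Modify $Y$ once more, so that the kernel extends to a subbundle $K\subset \bigoplus G_v$. By continuity $K$ is killed by \eqref{gradedcx}. Nothing so far depends on a choice of $M\in \Ll$.

\subsection{The complex}

Given $M\in \Ll$, fix an isomorphism $\gr M\cong \Phi$. For each boundary simplex $c$, choose a grading $M_c=\bigoplus _sM_{c,s}$ which splits the filtrations at all vertices of $c$. For an edge, this is possible by Definition \ref{stokesdef}. Define subbundles of $\Hom (M_c,\Nn _c)$ by
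$$
L_c^+=\bigoplus _s\Hom (M_{c,s},\Nn _{c,\leq s}),\qquad
L_c^-=\bigoplus _s\Hom (M_{c,s},\Nn _{c,<s}).
$$
Then $L_c^+/L_c^-\cong G_c$. For simplices not contained in the boundary, let $L_c^{\pm}=\Hom (M_c,\Nn _c)$.

As $M$ is a local system, an arrow $c\rightarrow c'$ induces a map $\Hom (M_c,\Nn _c)\rightarrow \Hom (M_{c'},\Nn _{c'})$. Over $Y^{\circ}$, the bundle $L_v^+$ consists of the maps preserving the filtration and $L_v^-$ of those strictly lowering it. Moreover $L_e^{\pm}=L_v^{\pm}+L_{v'}^{\pm}$ for a boundary edge. So the induced maps preserve $L^+$ and $L^-$, and give the maps of \eqref{gradedcx} on the quotients. By continuity this holds on $Y$.

The simplicial coboundary therefore defines a complex $C(M)$ with terms
$$
C^0=\Bigl\{ \phi \in \bigoplus _vL_v^+\ :\ \mbox{the image of }\phi \mbox{ in }\bigoplus G_v\mbox{ lies in }K\Bigr\} ,
$$
$$
C^1=\bigoplus _eL_e^-,\qquad C^2=\bigoplus _f\Hom (M_f,\Nn _f),
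$$
where $v,e,f$ run over all vertices, edges and triangles.

\begin{lemma}
\label{b1}
The complexes $C(M)$ satisfy {\rm (B1)}.
\end{lemma}
\begin{proof}
We have
$$
[C(M)]=[K]+\sum _c(-1)^{\dim c}[L_c^-].
$$
The isomorphism class of $L_c^-$ depends only on the ranks $n_s$, so this is independent of $M$.

The simplices not contained in the boundary contribute $(2-2g-m)n^2$ to the rank. On a boundary circle the vertices and edges cancel, except that an edge containing a crossing has rank larger by $n_sn_{s'}$. The total is $\dim \End (\Phi )+(2-2g-m)n^2-\nu =2-d$.
\end{proof}

\begin{lemma}
\label{b2}
The complexes $C(M)$ satisfy {\rm (B2)}.
\end{lemma}
\begin{proof}
Work over $T$, which we omit from the notation.

An element of $\ker \partial ^0$ is a collection of maps $\phi _v:M_v\rightarrow \Nn _v$, preserving the flags, such that the two ends of each edge induce the same map on that edge. The three vertices of a triangle then induce the same map on the triangle. This gives a morphism of representations $M\rightarrow \Nn$, which determines $\phi$.

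Conversely, a morphism gives a cocycle in $\bigoplus L_v^+$, whose image in $\bigoplus G_v$ is killed by \eqref{gradedcx}. If $T\subset Y^{\circ}$ this image lies in $K$, because \eqref{gradedcx} has constant rank there.

Orient the triangles by the orientation of $S$. Using the trace pairing, an element of $(C^2)^{\ast}$ is a collection of maps $\psi _f:\Nn _f\rightarrow M_f$. For a face $c$ of $f$, let $\psi _{f,c}$ be the composition
$$
\Nn _c\rightarrow \Nn _f\rightarrow M_f\cong M_c .
$$
Then $\psi$ is killed by $(\partial ^1)^{\ast}$ exactly when the following two conditions hold.
\begin{enumerate}
\item[(i)] If triangles $f,f'$ share an edge $e$, then $\psi _{f,e}=\psi _{f',e}$.
\item[(ii)] If $e\subset f$ is a boundary edge, then $\psi _{f,e}(\Nn _{e,<s})$ has zero component in $M_{e,s}$, for every sheet $s$.
\end{enumerate}
The triangles around a vertex are connected through shared edges containing that vertex. So by (i) and commutativity, $\psi _c:=\psi _{f,c}$ is independent of $f$ for every simplex $c$.

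Let $v$ be an end of a boundary edge $e$, and suppose $s<s'$ at $v$. Then $\Nn _{v,\leq s}$ maps into $\Nn _{e,<s'}$. By (ii), its image under $\psi _v$ has no component in $M_{e,s'}$. This holds for all $s'>s$, so $\psi _v(\Nn _{v,\leq s})\subset M_{v,\leq s}$. Thus $\psi$ extends to a morphism of representations $\Nn \rightarrow M$.

Conversely, any morphism satisfies (i). If $T\subset Y^{\circ}$, it sends $\Nn _{e,<s}$ into $M_{e,<s}$, which is a sum of pieces $M_{e,s'}$ with $s'\neq s$. So it satisfies (ii) too.
\end{proof}

\begin{theorem}
\label{diagrams}
For any diagram and any $\Phi$, the variety $P$ of stable Stokes local systems of type $\Phi$ with trivialized base fiber is irreducible or empty. If it is nonempty, its space of orbits has the dimension $d$ given by \eqref{dimdiag}.
\end{theorem}
\begin{proof}
Condition (A) was checked in Section \ref{cellular}, and (B) in Lemmas \ref{b1} and \ref{b2}. Apply Proposition \ref{crit}.
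\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{rh} and Lemma \ref{irrstable}, the points of $M(\widehat V)$ correspond bijectively to those of $\Ll$, which is irreducible by Theorem \ref{diagrams}.

The variety structure of \cite{Boalch, BY} is defined using monodromy and Stokes matrices. The flags are algebraic functions of these matrices, so the bijection is an injective morphism $M(\widehat V)\rightarrow \Mm$. Since $M(\widehat V)$ has pure dimension, each of its components has dense image in $\Ll$. By injectivity there is only one.
\end{proof}

\section{Irreducibility for multiplicative quiver varieties}
\label{irrquiver}

We reset the notation. Take a finite quiver and double it, adding a reverse arrow $a^{\ast}$ for each arrow $a$, with $a^{\ast \ast}=a$. Let $\epsilon (a)$ be $1$ on the original arrows and $-1$ on the new ones. Write $t(a)$ and $h(a)$ for the tail and head, and fix an order on the arrows.

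A representation of $\Lambda ^q$ consists of spaces $V_i$ and maps $x_a:V_{t(a)}\rightarrow V_{h(a)}$, such that every $u_a=1+x_ax_{a^{\ast}}$ is invertible and
$$
\prod _{h(a)=i}u_a^{\epsilon (a)}=q_i\in \cc ^{\ast}
$$
at each vertex $i$. We may assume that every vertex meets an arrow, since a stable representation which is nonzero at an isolated vertex is one-dimensional.

Let $P$ be the variety of $\theta$-stable representations on the spaces $\cc ^{n_i}$, and put
$$
d=2+\sum _an_{t(a)}n_{h(a)}-2\sum _in_i^2 .
$$
As $\det u_a=\det u_{a^{\ast}}$, the relations impose at most $\sum n_i^2-1$ conditions. The orbits of $\prod GL_{n_i}$ have dimension $\sum n_i^2-1$. So each component of $P$ has a space of orbits of dimension at least $d$.

\subsection{The compactification}

Let $a_1<\cdots <a_k$ be the arrows with head $i$. Let $g_j$ be the product of the first $j$ factors of the relation, so $g_0=1$ and $g_k=q_i$. For $a=a_j$, put $\alpha _a=g_{j-1}$ if $\epsilon (a)=1$, and $\alpha _a=g_j$ otherwise. Then $\alpha _au_a$ is the other one of $g_{j-1},g_j$. Put $\beta _a=\alpha _{a^{\ast}}x_{a^{\ast}}$.

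Define a quiver $\Gamma$ with nodes $(i,0)$, $a$ and $(i,2)$, and with arrows
$$
\iota _a:(h(a),0)\rightarrow a,\qquad x_a:(t(a),0)\rightarrow a,
$$
$$
\alpha _a:a\rightarrow (h(a),2),\qquad \beta _a:a\rightarrow (t(a),2).
$$
A representation $V$ of $\Lambda ^q$ gives one of $\Gamma$, with $V_i$ at $(i,0)$ and $(i,2)$, with $V_{h(a)}$ at $a$, and with $\iota _a=1$. This functor is fully faithful. The resulting representations satisfy the following relations.
\begin{enumerate}
\item[(R1)] $\alpha _ax_a=\beta _{a^{\ast}}\iota _{a^{\ast}}$.
\item[(R2)] For $a=a_j$, the maps $\alpha _a\iota _a$ and $\alpha _a\iota _a+\beta _{a^{\ast}}x_{a^{\ast}}$ are expressions for $g_{j-1}$ and $g_j$, in the order determined by $\epsilon (a)$. For $0<j<k$, the expressions for $g_j$ coming from $a_j$ and from $a_{j+1}$ are equal.
\end{enumerate}

Use the form
$$
\widetilde \theta (U)=\tau \sum _i(\dim U_{i,2}-\dim U_{i,0})+\theta \bigl( (\dim U_{i,0})_i\bigr)
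$$
with $\tau$ large. For a subrepresentation $U$ of $V$, each term of the first sum is nonnegative, since $\iota _a$ and $\alpha _a$ are invertible. If the sum is zero then $U_a=U_{h(a),0}$, and the $U_{i,0}$ form a subrepresentation for $\Lambda ^q$ which determines $U$. So $\theta$-stable representations become $\widetilde \theta$-stable. We get a map $P\rightarrow \Mm$ satisfying (A).

\subsection{The complex}

Let $\Nn$ be as in (B). It satisfies (R1) and (R2) by continuity. Given $M\in \Ll$, we put a bar over the maps belonging to $M$. Define
$$
C^0=\bigoplus _i\Hom (M_i,\Nn _{i,0}),\qquad C^1=\bigoplus _a\Hom (M_{t(a)},\Nn _a),
$$
$$
C^2=\bigoplus _i\Hom (M_i,\Nn _{i,2}),
$$
with differentials
\begin{align*}
(\partial ^0\phi )_a&=x_a\phi _{t(a)}-\iota _a\phi _{h(a)}\bar x_a,\\
(\partial ^1\xi )_i&=\sum _{h(a)=i}\epsilon (a)\, (\alpha _a\xi _a\bar x_{a^{\ast}}+\beta _{a^{\ast}}\xi _{a^{\ast}})(\bar \alpha _a\bar u_a)^{-1}.
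\end{align*}
At a point of $Y^{\circ}$ we find
$$
(\partial ^1\partial ^0\phi )_i=\sum _{j=1}^k\bigl( g_j\phi _i\bar g_j^{-1}-g_{j-1}\phi _i\bar g_{j-1}^{-1}\bigr) =0,
$$
so this is a complex by continuity. Its terms are independent of $M$ and it has rank $2-d$, which gives (B1).

\begin{lemma}
\label{b2quiver}
These complexes satisfy {\rm (B2)}.
\end{lemma}
\begin{proof}
Suppose $\partial ^0\phi =0$. Put $\phi _a=\iota _a\phi _{h(a)}$ and $\phi '_a=\alpha _a\phi _a\bar \alpha _a^{-1}$. Then $x_a\phi _{t(a)}=\phi _a\bar x_a$, and (R1) gives
$$
\beta _{a^{\ast}}\phi _{a^{\ast}}=\alpha _ax_a\phi _{t(a)}=\phi '_a\bar \beta _{a^{\ast}}.
$$
It follows that both expressions $g$ attached to $a$ in (R2) satisfy $g\phi _{h(a)}=\phi '_a\bar g$. The $\bar g_j$ are invertible, so $\phi '_{a_j}=\phi '_{a_{j+1}}$. Placing this common map at $(i,2)$ gives a morphism $M\rightarrow \Nn$.

Now consider maps $\psi _i:\Nn _{i,2}\rightarrow M_i$, and put $\psi _a=\bar \alpha _a^{-1}\psi _{h(a)}\alpha _a$. The coefficient of $\xi _a$ in $\sum _i{\rm tr}(\psi _i(\partial ^1\xi )_i)$ is
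$$
\epsilon (a)\bigl( \bar x_{a^{\ast}}\bar u_a^{-1}\psi _a-\bar u_{a^{\ast}}^{-1}\bar \alpha _{a^{\ast}}^{-1}\psi _{t(a)}\beta _a\bigr) .
$$
Since $\bar x_{a^{\ast}}\bar u_a=\bar u_{a^{\ast}}\bar x_{a^{\ast}}$, the equation $(\partial ^1)^{\ast}\psi =0$ says that $\psi _{t(a)}\beta _a=\bar \beta _a\psi _a$ for all $a$.

Assume this, and put $\psi '_a=\psi _a\iota _a$. Applying $\psi _{h(a)}$ to (R1) gives $\psi _ax_a=\bar x_a\psi '_{a^{\ast}}$. Hence both expressions $g$ attached to $a$ satisfy $\psi _{h(a)}g=\bar g\psi '_a$, and so $\psi '_{a_j}=\psi '_{a_{j+1}}$. Placing this common map at $(i,0)$ gives a morphism $\Nn \rightarrow M$.

In both cases every morphism arises in this way, and the calculations are valid over any $T$.
\end{proof}

Theorem \ref{quivers} now follows from Proposition \ref{crit}.

\section{Irreducibility for sheaves on a Poisson surface}
\label{irrsheaves}

Use the notation of Theorem \ref{sheaves}, and put $d=2-\chi (v,v)-\dim \End (F)$. Let $\Mm =R/\!/SL_N$ be the Gieseker moduli space, where $R$ is the usual open subscheme of a ${\rm Quot}$ scheme. Let $P$ parametrize a stable point $E$ of $R$ together with a map $E\rightarrow F$ making \eqref{restr} exact. It is open in a relative $\Hom$ scheme over $R$, and its image $\Ll$ is the locus in the theorem.

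\begin{lemma}
\label{asheaves}
Condition {\rm (A)} holds.
\end{lemma}
\begin{proof}
The fibers are the orbits of the connected group $GL_N\times \Aut (F)$. They have dimension $N^2+\dim \End (F)-1$.

Put $e_i=\dim \Ext ^i(E,E\otimes K_X)$. Since $E$ is simple, $e_2=1$ by Serre duality. By \eqref{restr}, $e_0=0$ unless $F=0$, in which case $e_0=1$.

Consider a deformation $E_A\rightarrow F\otimes A$ of the pair $E\rightarrow F$ over $A=\cc [t]/(t^k)$. Its kernel is $E_A\otimes K_X$, and its first order deformations are classified by $\Ext ^1(E_A,E_A\otimes K_X)$. The complex $R\Hom (E_A,E_A\otimes K_X)$ has a minimal model $A^{e_0}\rightarrow A^{e_1}\rightarrow A^{e_2}$. The second differential vanishes by duality, because the identity of $E$ lifts. The first vanishes too, because $\sigma ^{-1}$ lifts when $F=0$.

So the groups $\Ext ^1$ surject onto each other as $k$ decreases. By the $T^1$-lifting theorem \cite{Kawamata}, this implies that the pair is unobstructed. Hence $P$ is smooth of dimension $N^2+e_1-e_0=N^2+1-\chi (v,v)$. Subtracting the dimension of the fibers leaves $d$.
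\end{proof}

\begin{lemma}
\label{bsheaves}
Condition {\rm (B)} holds.
\end{lemma}
\begin{proof}
Let $\Nn$ be a family as in (B), and let $\pi :X\times Y\rightarrow Y$ be the projection. For a coherent sheaf $B$ on $X$, put $D(B)=R\pi _{\ast}R{\mathcal H}om(\Nn ,B_Y)$. This is a perfect complex of amplitude $[0,2]$, commuting with base change.

Represent $D(F)$ by vector bundles $G^0\rightarrow G^1\rightarrow G^2$. At $y\in Y^{\circ}$ the kernel of the first map is $\Hom (\Nn _y,F)\cong \End (F)$, so that map has constant rank on $Y^{\circ}$. After a modification, its kernel extends to a subbundle $K\subset G^0$, which we view as a subcomplex.

For $M\in \Ll$, the sequence \eqref{restr} gives a triangle $D(M\otimes K_X)\rightarrow D(M)\rightarrow D(F)$. Let $C'$ be the fiber of $D(M)\rightarrow G^{\bullet}/K$. There are triangles
$$
C'\rightarrow D(M)\rightarrow G^{\bullet}/K,\qquad D(M\otimes K_X)\rightarrow C'\rightarrow K.
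$$
By the second one, $C'$ can be represented by vector bundles in degrees $0,1,2$, and it has rank $\chi (v,v)+\dim \End (F)=2-d$. By Grothendieck-Riemann-Roch, its Chern character is independent of $M$.

The first triangle identifies $H^0(C'_T)$ with the kernel of
$$
\Hom (\Nn _T,M_T)\rightarrow H^0((G^{\bullet}/K)_T),
$$
and the target is zero if $T\subset Y^{\circ}$. The second triangle gives $H^2(C'_T)=H^2(D(M\otimes K_X)_T)$. By relative Serre duality, the $\Oo _T$-dual of this is $\Hom (M_T,\Nn _T)$. So the dual of $C'$, placed in degrees $0,1,2$, satisfies (B1) and (B2).
\end{proof}

Proposition \ref{crit} completes the proof of Theorem \ref{sheaves}.

\section{Example with reducible local systems}
\label{example}

Without stability, the variety \eqref{surface} need not even be connected. Take rank two and three tame points on the sphere, and fix distinct nonzero numbers $a,b$. Ask that $\mu _1$ be unipotent and different from the identity, that $\mu _2$ have eigenvalues $a,b$, and that $\mu _3$ have eigenvalues $a^{-1},b^{-1}$.

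Diagonalize $\mu _2$ and write $\mu _1=1+N$. The relation $\mu _1\mu _2\mu _3=1$ can be solved exactly when ${\rm tr}(N\mu _2)=0$. Together with ${\rm tr}(N)=0$, this says that the diagonal of $N$ vanishes. As $N$ is nilpotent and nonzero, exactly one of its two other entries is nonzero. So there are two connected components, both consisting of reducible local systems.

They have the same semisimplification. Thus the example does not rule out irreducibility of the whole affine wild character variety, including its semisimple points, in analogy with the tame theorem of \cite{Shu}. We have not proved that. The obstacle for our argument is that a reducible $M$ may share a Jordan-H\"older factor with an object on the boundary.

\end{document}
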